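\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Fc}{\mathcal F}
\newcommand{\ep}{\varepsilon}
\newcommand{\jap}[1]{\langle #1\rangle}

\title{Blowup on a star of half-lines for the supercritical\\ semilinear heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
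\maketitle

\begin{abstract}
We study the blowup set of the equation
$$\partial_t u=\Delta u+|u|^{p-1}u,\qquad u(\cdot,0)\in L^\infty(\R^4).$$
For a dense set of exponents in an interval $(p_*,5)$, we construct a Type I solution whose blowup set is exactly a union of $k\ge3$ half-lines issuing from one point. Hence, in every dimension $N\ge4$, a blowup set need not be a manifold, nor a real analytic set. The examples previously known in the whole space were finite sets, unions of concentric spheres, and their products with linear spaces. Our solution is self-similar and changes sign. Its profile is a constant perturbed by two thin necklaces of opposite signs. We reduce the construction to a problem in five dimensions, in which the exponent $p$ is one of the unknowns, and solve it by a topological argument.
\end{abstract}

\section{Introduction.}

This paper is concerned with the semilinear heat equation
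\begin{equation}\label{eq:u}
\partial_t u=\Delta u+|u|^{p-1}u,\qquad u(\cdot,0)=u_0\in L^\infty(\R^N),\qquad p>1.
\end{equation}
When the maximal existence time $T$ is finite, we call $x_0$ a blowup point if $u$ is unbounded in every neighborhood of $(x_0,T)$. The blowup points form a closed set, the blowup set. Our goal is to construct a solution whose blowup set has a singular point, and to determine that set exactly.

We first describe the problem briefly for specialists. The background and the statement follow in Section \ref{sec:lit}.

\subsection{A short account for the specialist.}

It is an old question whether a solution of \eqref{eq:u} can blow up on anything other than a finite set, a union of concentric spheres, or a set obtained from these by adding idle variables. Two obstacles have to be overcome.

\smallskip
\noindent$\bullet$ \emph{Infinitely many conditions.} All the points of a blowup curve have to blow up at the same instant. This is one condition for each point, and the smoothing effect of the equation makes it hard to adjust them through the initial data. For a sphere, rotation invariance reduces these conditions to one. We use the invariance under \emph{scaling} for the same purpose, since the orbits of the dilations are half-lines.

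\smallskip
\noindent$\bullet$ \emph{No free parameter.} The remaining condition has to be met by a self-similar profile, that is, by a solution of an elliptic problem which contains no data to adjust. We use $p$ as the parameter. This requires a family of nonradial profiles whose behavior at infinity can be computed, and changes as $p$ varies. Most of the paper is devoted to building such a family.

\subsection{Earlier work and statement of the result.}\label{sec:lit}

Single point blowup goes back to Weissler \cite{We} and to Friedman and McLeod \cite{FM}. Merle \cite{Me} constructed solutions blowing up at finitely many prescribed points, and Giga and Kohn \cite{GK89} gave a solution blowing up on a sphere. In one space dimension, blowup points are isolated in the setting of Chen and Matano \cite{CM}. In the Sobolev subcritical range $(N-2)p<N+2$, Vel\'azquez \cite{Ve} proved that the blowup set of a nonnegative solution which is not constant in space has locally finite $(N-1)$-dimensional measure. Zaag \cite{Za02,Za06} proved that it is a $C^2$ manifold under assumptions of continuity and nondegeneracy.

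The problem of constructing other blowup sets is discussed, in the subcritical range, in \cite{Za02}. Twenty years later, Merle and Zaag \cite{MZ21} could still list only finite sets and concentric spheres as examples. In \cite{MZ22} they built a solution with a cross-shaped profile, but that solution blows up at the origin only.

For $p>\frac{N+2}{N-2}$ there may be nontrivial self-similar solutions
\begin{equation}\label{eq:ss}
u(x,t)=(T-t)^{-\beta}\,w\Big(\frac{x}{\sqrt{T-t}}\Big),\qquad \beta=\frac1{p-1},
\end{equation}
where the profile $w$ is a bounded solution of
\begin{equation}\label{eq:w}
\Delta w-\tfrac12\,y\cdot\nabla w-\beta w+|w|^{p-1}w=0.
\end{equation}
Besides the constants $0$ and $\pm\kappa$, where $\kappa=\beta^\beta$, radial profiles were found by Troy \cite{Tr}, Lepin \cite{Le}, and Budd and Qi \cite{BQ}; see also Collot, Rapha\"el and Szeftel \cite{CRS}. They lead to single point blowup. So do the anisotropic solutions of Merle, Rapha\"el and Szeftel \cite{MRS} and the collapsing tubes of del Pino, Musso, Wei and Zhou \cite{dPMWZ}. In their study of positive solutions, Wang, Wei and Wu \cite{WWW} showed that a supercritical Type I blowup set is the union of a rectifiable set and a set of dimension at most $N-3$. To our knowledge, no solution of \eqref{eq:u} whose blowup set fails to be a manifold was known, for any $N$ and $p$.

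For an integer $k\ge3$, consider the star
$$\Sigma_k=\Big\{\Big(r\cos\frac{2\pi j}k,\ r\sin\frac{2\pi j}k,\ 0,\ 0\Big):\ r\ge0,\ j=1,\dots,k\Big\}\subset\R^4 .$$
Our result is the following.

\begin{theorem}[Existence of a solution blowing up exactly on a star]\label{th:main}
Let $N=4$. There is $p_*\in(3,5)$ with the following property. For every nonempty open interval $I\subset(p_*,5)$ and every sufficiently large integer $k$, there exist $p\in I$ and a bounded classical solution $w$ of \eqref{eq:w} such that, for any $T>0$, the solution \eqref{eq:ss} of \eqref{eq:u} satisfies:

\noindent$(i)$ Its blowup set is $\Sigma_k$, and $u(x_0,t)\to+\infty$ as $t\to T$ for every $x_0\in\Sigma_k$.

\noindent$(ii)$ For every $x_0\in\Sigma_k\setminus\{0\}$, locally uniformly in $y$,
$$(T-t)^{\beta}\,u\big(x_0+y\sqrt{T-t},t\big)\to\kappa\qquad\text{as }t\to T.$$

\noindent$(iii)$ As $t\to T$, $u(\cdot,t)$ converges locally uniformly in $\R^4\setminus\Sigma_k$ to a positive function which is homogeneous of degree $-\frac2{p-1}$.
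\end{theorem}

\begin{corollary}[Singular blowup sets]
For every $N\ge4$ and a dense set of $p\in(p_*,5)$, equation \eqref{eq:u} has a solution with $\|u(t)\|_{L^\infty}=C(T-t)^{-\beta}$ whose blowup set is neither a topological manifold nor a real analytic set in any neighborhood of the origin.
\end{corollary}

\begin{proof}
Take $k$ odd and add $N-4$ idle variables. The blowup set $\Sigma_k\times\R^{N-4}$ consists of $k\ge3$ half-spaces of dimension $N-3$ with a common boundary, so it is not a manifold. An analytic function which vanishes on it near the origin also vanishes on the negative $x_1$-axis near the origin, and this half-line is not in the set.
\end{proof}

\begin{remark}
The limits of the theorem should be kept in mind. The exponent is supercritical and is selected by the construction, the solution changes sign in the region $|x|\le2\sqrt{T-t}$, and the blowup set is unbounded. We prove nothing about subcritical exponents, positive solutions, or compact sets such as an ellipse.
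\end{remark}

\begin{remark}
In the analogy between \eqref{eq:w} and the equation of self-shrinkers of the mean curvature flow (see \cite{WWW}), the constant $\kappa$ corresponds to the round cylinder. Ilmanen \cite{Il} conjectured that an embedded shrinker in $\R^3$ with a cylindrical end is a cylinder. Our profile tends to $\kappa$ along $k$ rays and to $0$ along all the others. Thus the corresponding rigidity fails for \eqref{eq:w}.
\end{remark}

\subsection{Plan of the proof of Theorem \ref{th:main}.}

The general scheme is that of Bricmont and Kupiainen \cite{BK} and Merle and Zaag \cite{MZ97}: linearize, reduce to finitely many modes, and conclude by topology. Here it is applied to the stationary equation \eqref{eq:w}, in four steps.

\smallskip
\noindent\emph{(i) The approximate profile.} For $p$ slightly below $5$, the equation $\Delta U+U^p=0$ in $\R^4$ has a positive solution which is periodic in one variable and decays in the other three. We wrap $k$ periods of $U$ around a circle in the $(y_1,y_2)$-plane, and about $4k$ periods of $-U$ around a circle in the $(y_3,y_4)$-plane. We add these two \emph{necklaces} to $\kappa$. The use of the number of bumps as a large parameter is borrowed from Wei and Yan \cite{WY} and from del Pino, Musso, Pacard and Pistoia \cite{dPMPP}.

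\smallskip
\noindent\emph{(ii) The reduction.} We truncate the nonlinearity for large $|y|$ and solve the equation up to four Lagrange multipliers. The remainder is measured in a weighted $L^\infty$ norm. As in Masmoudi and Zaag \cite{MaZ} and Ghoul, Nguyen and Zaag \cite{GNZ}, the weight grows fast enough for the drift to dominate the bounded potentials.

\smallskip
\noindent\emph{(iii) The topological argument.} We have five parameters. Four of them cancel the multipliers. At one end of the range of the fifth, the solution falls below $\kappa$ at infinity, and at the other end it is unbounded. We find a solution which does neither. An inequality of Friedman and McLeod \cite{FM} shows that the truncation has no effect on it.

\smallskip
\noindent\emph{(iv) The blowup set.} This solution blows up on a cone different from $\{0\}$. Two monotonicity properties force that cone to be $\Sigma_k$.

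\smallskip
\noindent The paper has three more sections and an appendix.\\
- Section \ref{sec:formal} introduces the linearized operator and the necklaces, and derives the finite dimensional problem formally.\\
- Section \ref{sec:proof} proves Theorem \ref{th:main}, assuming the reduction (Proposition \ref{pr:red}).\\
- Section \ref{sec:red} proves the reduction.\\
- The appendix constructs $U$ and proves a lemma on the local behavior of $u$.

\section{The linearized operator and a formal derivation of the profile.}\label{sec:formal}

From now on $N=4$. We write $\alpha=2\beta=\frac2{p-1}$, $f(w)=|w|^{p-1}w$ and $\jap y=(1+|y|^2)^{1/2}$, and $B_r$ is the ball of radius $r$ centered at the origin. We use the polar coordinates
$$y=(y',y'')\in\R^2\times\R^2,\qquad y'=r_1e^{i\theta_1},\qquad y''=r_2e^{i\theta_2}.$$
Given integers $k_1,k_2\ge3$, let $\Gamma$ be the group generated by the four maps $\theta_j\mapsto-\theta_j$ and $\theta_j\mapsto\theta_j+2\pi/k_j$, $j=1,2$.

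\subsection{Spectrum and maximum principle.}

Let
$$\Ac=\Delta-\tfrac12y\cdot\nabla,\qquad \Lc=\Ac+1,\qquad\rho(y)=(4\pi)^{-2}e^{-|y|^2/4}.$$
We also write $\rho(R)$ for the value of $\rho$ on $|y|=R$. Since $p\kappa^{p-1}=1+\beta$, the operator $\Lc$ is the linearization of \eqref{eq:w} at $\kappa$. The operator $\Ac$ is self-adjoint on $L^2_\rho$ and generates a semigroup which preserves positivity. Its spectrum consists of the eigenvalues $-n/2$, $n\in\mathbb N$, whose eigenfunctions are the Hermite polynomials of degree $n$. The $\Gamma$-invariant part of $\ker\Lc$ is therefore spanned by
$$H_1=1-\frac{r_1^2}4,\qquad H_2=1-\frac{r_2^2}4 .$$
Under the probability measure $\rho\,dy$, the variables $r_j^2/4$ are independent and exponentially distributed with mean $1$. Hence $H_1,H_2$ are orthonormal and, with $a\cdot H=a_1H_1+a_2H_2$,
\begin{equation}\label{eq:cubic}
\int(a\cdot H)^2H_j\,\rho=-2a_j^2 .
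\end{equation}
Expanding $\int|\nabla(z\sqrt\rho)|^2\ge0$ gives
\begin{equation}\label{eq:hardy}
\int|\nabla z|^2\rho\ge\int\Big(\frac{|y|^2}{16}-1\Big)z^2\rho,\qquad z\in H^1_\rho(\R^4).
\end{equation}

\begin{lemma}[Maximum principle far from the origin]\label{le:mp}
Let $\mathcal O\subset\R^4$ be open and let $c\in L^\infty(\mathcal O)$ satisfy $c<\frac{|y|^2}{16}-1$. Suppose that $z\in H^1_\rho(\mathcal O)\cap C(\overline{\mathcal O})$ satisfies $\Ac z+cz\ge0$ weakly in $\mathcal O$, and $z\le0$ on $\partial\mathcal O$. Then $z\le0$.
\end{lemma}

\begin{proof}
Testing with $z_+\rho$ gives $\int|\nabla z_+|^2\rho\le\int cz_+^2\rho$, so $z_+=0$ by \eqref{eq:hardy}.
\end{proof}

\subsection{Periodic solutions and necklaces.}

Let $\Cc=\R^3\times(\R/2\pi\mathbb Z)$, with coordinates $(\xi,\tau)$. Let $X_m$ be the Banach space of continuous functions $g$ on $\Cc$ which are even in $\tau$ and have finite norm $\sup\jap\xi^m|g|$. The next statement is proved in Appendix \ref{app:U}.

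\begin{proposition}[A periodic solution of the Lane--Emden equation]\label{pr:U}
There exist $p_*\in[\frac92,5)$ and a continuous map $(p_*,5)\ni p\mapsto U\in X_1$ such that $U$ is positive, smooth, radial in $\xi$, and solves $\Delta U+U^p=0$ on $\Cc$. Moreover, locally uniformly in $p$:

\noindent$(i)$ $|\nabla^iU|\le C\jap\xi^{-1-i}$ for $i=0,1,2$.

\noindent$(ii)$ The solutions $z\in X_1$ of $\Delta z+pU^{p-1}z=0$ are spanned by $\partial_{\xi_1}U,\partial_{\xi_2}U,\partial_{\xi_3}U$.

\noindent$(iii)$ For each $A>0$ there is $c_A>0$ such that $\partial_\tau U\le-c_A\sin\tau$ for $|\xi|\le A$, $0\le\tau\le\pi$.
\end{proposition}

For these exponents we have $\frac12<\alpha<\frac47$ and $\frac23<\kappa<\frac34$.

Given $R_1,R_2\in[1,\frac32]$, consider the circles
$$S_1=\{r_1=R_1,\ y''=0\},\qquad S_2=\{y'=0,\ r_2=R_2\}.$$
Let $d_j$ be the distance to $S_j$. The tubes $T_j=\{d_j<\frac12\}$ are disjoint and lie in $B_2$. With $\delta_j=R_j/k_j$, we use the \emph{inner coordinates}
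$$\xi=\frac{(r_1-R_1,y'')}{\delta_1},\quad\tau=k_1\theta_1\quad\text{on }T_1,\qquad\quad \xi=\frac{(r_2-R_2,y')}{\delta_2},\quad\tau=k_2\theta_2\quad\text{on }T_2 .$$
A $\Gamma$-invariant function $g$ on $T_j$ becomes a function on $\{|\xi|<1/(2\delta_j)\}\subset\Cc$. It is even in $\tau$, and invariant under the rotation of angle $2\pi/k_{3-j}$ in the $(\xi_2,\xi_3)$-plane. We have
\begin{gather}
\int_{T_j}g\,dy=\delta_j^3\int g\,r_j\,d\xi\,d\tau,\qquad y\cdot\nabla=\frac{R_j}{\delta_j}\partial_{\xi_1}+\xi\cdot\nabla_\xi,\label{eq:vol}\\
\Ac=\frac1{\delta_j^2}\Big(\Delta_\xi+\frac{R_j^2}{r_j^2}\partial_\tau^2\Big)+\frac1{\delta_j}\Big(\frac1{r_j}-\frac{R_j}2\Big)\partial_{\xi_1}-\frac12\xi\cdot\nabla_\xi .\label{eq:Ain}
\end{gather}
Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. The necklaces are
\begin{equation}\label{eq:V}
V_j=\chi_j\,\delta_j^{-\alpha}U(\xi,\tau),\quad\text{where }\chi_j=\chi(5d_j),\qquad\text{and we set}\quad V=V_1-V_2 .
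\end{equation}

\subsection{A formal computation.}

This subsection only motivates the definitions which follow. Let $k_1=k$ and $k_2$ be large and comparable, and look for a solution of \eqref{eq:w} of the form
$$w\approx\kappa+V+\ep\,a\cdot H,\qquad\ep^2=k^{\alpha-1}.$$
The Gaussian energy of $V_j$ is proportional to $R_j^{2-2\alpha}e^{-R_j^2/4}$. It is stationary at $R_j=R_*$, where $R_*^2=4(1-\alpha)$.

Seen from a distance, $V_j^p$ is a source on $S_j$ of mass proportional to $k_j^{\alpha-1}$. For $R_j=R_*$, we have $H_j=\alpha$ on $S_j$ and $H_j=1$ on the other circle. Projecting \eqref{eq:w} on $H_1,H_2$ and using \eqref{eq:cubic}, we find for some $\mu>0$
$$\frac p\kappa a_1^2=\mu(\alpha-\nu),\qquad\frac p\kappa a_2^2=\mu(1-\alpha\nu),\qquad\text{where }\nu=(k_1/k_2)^{1-\alpha}.$$
Thus $a_2$ can stay positive while $a_1$ crosses zero. This happens at the exponent for which $k_1/k_2=\alpha^{1/(1-\alpha)}$, and it is the reason for the negative necklace. For $a_1>0$ the profile decreases in all directions, whereas for $a_1<0$ it increases along the plane $y''=0$. Our solution lies at the transition.

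\section{Proof of Theorem \ref{th:main}, assuming the technical results.}\label{sec:proof}

\subsection{Choice of the parameters.}

Fix $p_-<p_0<p_+$ in $I$. The function $\alpha\mapsto\alpha^{1/(1-\alpha)}$ is strictly increasing on $(0,1)$, because its logarithmic derivative is $(\frac1\alpha-1+\log\alpha)/(1-\alpha)^2>0$. Let $\vartheta\in(0,1)$ be its value at $\alpha=2/(p_0-1)$. For $p\in[p_-,p_+]$ and $k$ large, we set
$$k_1=k,\qquad k_2=\lceil k/\vartheta\rceil,\qquad\ep=k^{-(1-\alpha)/2},\qquad\nu=\vartheta^{1-\alpha},\qquad R_*=2\sqrt{1-\alpha}.$$
Then $\alpha>\nu$ at $p=p_-$, and $\alpha<\nu$ at $p=p_+$. Also $\ep\le k^{-3/14}$ and $1.3<R_*<1.42$.

Our parameter is $\lambda=(p,\sigma_1,\sigma_2,a_1,a_2)$, and the radii are $R_j=R_*+\sigma_j$. With $\mu(R)=R^{2-\alpha}\rho(R)\int_\Cc U^p$, define
\begin{equation}\label{eq:M}
\begin{aligned}
M_1(\lambda)&=-\frac p\kappa a_1^2+\Big(1-\frac{R_1^2}4\Big)\mu(R_1)-\nu\,\mu(R_2),\\
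M_2(\lambda)&=-\frac p\kappa a_2^2+\mu(R_1)-\nu\Big(1-\frac{R_2^2}4\Big)\mu(R_2).
\end{aligned}
\end{equation}
These functions are continuous and do not depend on $k$. For $\sigma_1=\sigma_2=0$ they equal $-\frac p\kappa a_1^2+\mu(R_*)(\alpha-\nu)$ and $-\frac p\kappa a_2^2+\mu(R_*)(1-\alpha\nu)$. We can therefore fix $a_0>0$ and $a_->0$ small, $a_+$ large, and then $\sigma_0\in(0,\frac1{20})$ small, so that on the box
$$\Dc=\{p_-\le p\le p_+,\quad|\sigma_1|,|\sigma_2|\le\sigma_0,\quad|a_1|\le a_0,\quad a_-\le a_2\le a_+\}$$
we have
\begin{equation}\label{eq:signs}
\pm M_1<0\ \text{ when }p=p_\pm,\qquad\pm M_2<0\ \text{ when }a_2=a_\pm .
\end{equation}
In what follows $k$ is large. Unless we say otherwise, constants do not depend on $k$ or on $\lambda\in\Dc$, and $o(\cdot)$ refers to $k\to\infty$, uniformly in $\lambda\in\Dc$ and in $y$.

\subsection{The truncated problem and its reduction.}

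Define $\tilde f$ on $\R$ by $\tilde f(0)=\tilde f'(0)=0$ and $\tilde f''(w)=p(p-1)w_+^{p-2}\chi(w)$. Then $\tilde f\in C^4$ and
\begin{equation}\label{eq:ft}
\tilde f=f\ \text{ on }[0,1],\qquad\tilde f''\ge0,\qquad0\le\tilde f'\le80,\qquad w\tilde f'(w)\le p\tilde f(w).
\end{equation}
The last inequality holds because $w^{-p}\tilde f(w)=p(p-1)\int_0^1(1-t)t^{p-2}\chi(tw)\,dt$ is nonincreasing for $w>0$. We set
$$F(y,w)=f(w)\ \text{ if }|y|\le3,\qquad F(y,w)=\tilde f(w)\ \text{ if }|y|>3.$$
To account for the radial displacement of the necklaces, we introduce
$$Z(\xi,\tau)=\chi(|\xi|)\,\partial_{\xi_1}U(\xi,\tau),\qquad Z_j=\delta_j^{-\alpha-2}Z\ \text{ on }T_j,\qquad Z_j=0\ \text{ elsewhere}.$$
The average of $U$ in $\tau$ is radial and strictly superharmonic, so $\int_\Cc Z\,\partial_{\xi_1}U>0$.

\begin{definition}[Weights and norms]
Let $d=\min(d_1,d_2)$, $\ell=(d^2+k^{-2})^{1/2}$, $v=\ep^2/\ell$ and $\gamma=e^{|y|^2/16}$. We define
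$$\omega=v+\ep\gamma,\qquad\omega_*=\ep^2k^{-1}\ell^{-4}+\ep\,\ell^{-7/4}+\ep\jap y^2\gamma,$$
and, for $\Gamma$-invariant functions, $\|\psi\|=\sup|\psi|/\omega$ and $\|g\|_*=\sup|g|/\omega_*$.
\end{definition}

On $T_j$, the quantity $\jap\xi$ is comparable to $k\ell$, and $\delta_j^{-\alpha}$ is comparable to $k^\alpha=\ep^2k$. Since $\alpha(p-1)=2$, it follows that
\begin{equation}\label{eq:v}
|V|\le Cv,\qquad v^{p-1}=k^2(k\ell)^{1-p},\qquad|Z_j|\le C\omega_* .
\end{equation}

The following proposition is the main technical step. It is proved in Section \ref{sec:red}.

\begin{proposition}[Reduction to five parameters]\label{pr:red}
For $k$ large and every $\lambda\in\Dc$, there are real numbers $c_1,c_2,e_1,e_2$ and a $\Gamma$-invariant function
$$w=\kappa+V+\ep\,a\cdot H+\psi\in C^4(\R^4)$$
such that
\begin{equation}\label{eq:proj}
\Ac w-\beta w+F(y,w)=\sum_{j=1}^2(c_jZ_j+e_jH_j).
\end{equation}
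They have the following properties.

\noindent$(i)$ (Size of the remainder) $\|\psi\|=o(1)$.

\noindent$(ii)$ (Continuity) For fixed $k$, the numbers $c_j,e_j$ and the function $w\in C_{loc}(\R^4)$ depend continuously on $\lambda$.

\noindent$(iii)$ (Neutral modes) $\ep^{-2}e_j=M_j(\lambda)+o(1)$.

\noindent$(iv)$ (Radial modes) $(-1)^jc_j\sigma_j>0$ when $|\sigma_j|=\sigma_0$.
\end{proposition}

Let $\Nc\subset\Dc$ be the compact set on which $c_1=c_2=e_1=e_2=0$.

\subsection{Behavior in the outer region.}

Let $\lambda\in\Nc$. On any fixed annulus $\{\frac52\le|y|\le K'+1\}$ we have $w=\kappa+O(\ep)$, so that $F(y,w)=f(w)=\tilde f(w)$ there. Elliptic estimates give $w-\kappa=O(\ep)$ in $C^1$, and hence $\Lc\psi=O(\ep^2)$ in $C^1$, on a slightly smaller annulus. Since $\psi=o(\ep)$, Schauder estimates yield, for each fixed $K'$,
\begin{equation}\label{eq:ann}
w=\kappa+\ep\,\big(a\cdot H+o(1)\big)\qquad\text{in }C^2(\{3\le|y|\le K'\}).
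\end{equation}

Let $K=40$ and $\Omega=\{|y|>K\}$. In $\Omega$ we have
\begin{equation}\label{eq:ext}
\Ac w-\beta w+\tilde f(w)=0,
\end{equation}
and Lemma \ref{le:mp} applies there to every bounded potential $c\le80$. Interior estimates on balls of radius $1/|y|$, applied to \eqref{eq:ext} and to its first derivatives, give $|\nabla^iw|\le C\jap y^i\gamma$ in $\Omega$ for $i\le2$. So all the functions to which we apply Lemma \ref{le:mp} below belong to $H^1_\rho$.

\begin{lemma}[Two ways of leaving the neighborhood of $\kappa$]\label{le:out}
There is a constant $C_0$ such that, for $k$ large and $\lambda\in\Nc$:

\noindent$(i)$ $w>0$ and $\beta w+\frac12y\cdot\nabla w>0$ in $\overline\Omega$.

\noindent$(ii)$ If $w>\kappa+C_0\ep$ at some point of $\overline\Omega$, then $w$ is unbounded.

\noindent$(iii)$ If $\max_{|y|=r}w<\kappa$ for some $r\ge K$, then $w$ is bounded.
\end{lemma}

\begin{proof}
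We have $w>\frac12$ on $\partial\Omega$. Lemma \ref{le:mp}, applied to $-w$ with $c=\tilde f(w)/w-\beta$, and the strong maximum principle give $w>0$.

Let $\eta=32(a_0+a_++1)\ep<1$. Following \cite{FM}, consider
$$J=\Delta w+\eta\tilde f(w)=\beta w+\tfrac12y\cdot\nabla w-(1-\eta)\tilde f(w).$$
Since $\Delta H_j=-1$ and $\tilde f(\frac12)\ge\frac1{32}$, \eqref{eq:ann} gives $J\ge0$ on $\partial\Omega$. Put $\mathcal M=\Ac+\tilde f'(w)-p\beta$. From \eqref{eq:ext} and $1+\beta=p\beta$, we obtain
$$\mathcal M(\Delta w)=-\tilde f''(w)|\nabla w|^2,\qquad\mathcal M\big(\tilde f(w)\big)=\tilde f''(w)|\nabla w|^2+\beta\big(w\tilde f'(w)-p\tilde f(w)\big).$$
By \eqref{eq:ft}, $\mathcal MJ\le0$. Lemma \ref{le:mp} gives $J\ge0$, that is,
\begin{equation}\label{eq:J}
\tfrac12y\cdot\nabla w\ge(1-\eta)\tilde f(w)-\beta w\qquad\text{in }\overline\Omega .
\end{equation}
This completes $(i)$.

The right-hand side of \eqref{eq:J} is a convex function of $w$. It vanishes at $0$ and at $\kappa(1-\eta)^{-\beta}\le\kappa+C_0\ep$, and it is positive and increasing beyond that value. Integrating \eqref{eq:J} along a ray gives $(ii)$.

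For $(iii)$, let $m=\max_{|y|=r}w\in(0,\kappa)$. Then $\Ac(w-m)+c(w-m)=\beta m-m^p\ge0$ for some bounded $c\le80$. By Lemma \ref{le:mp}, $w\le m$ for $|y|\ge r$.
\end{proof}

\subsection{The topological argument.}

\begin{proposition}[A bounded profile which does not decay]\label{pr:top}
For $k$ large there is $\lambda\in\Nc$ such that $w$ is a bounded solution of \eqref{eq:w}, $0<w\le1$ outside $T_1\cup T_2$, and
\begin{equation}\label{eq:max}
\max_{|y|=r}w\ge\kappa\qquad\text{for all }r\ge K.
\end{equation}
\end{proposition}

\begin{proof}
Consider
$$\Nc_+=\Big\{\lambda\in\Nc:\ \sup_\Omega w>1\Big\},\qquad\Nc_-=\Big\{\lambda\in\Nc:\ \max_{|y|=r}w<\kappa\text{ for some }r\ge K\Big\}.$$
Both sets are open in $\Nc$, by Proposition \ref{pr:red}$(ii)$. They are disjoint by Lemma \ref{le:out}, since $\kappa+C_0\ep<1$.

\smallskip
\noindent\emph{Step 1: The faces $a_1=\pm a_0$.} Fix $K'>K$, independent of $k$, so large that
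$$a_0+a_+-\min(a_0,a_-)\frac{K'^2}4\le-1,\qquad a_0\Big(\frac{K'^2}4-1\Big)\ge C_0+1.$$
Let $\lambda\in\Nc$. If $a_1=a_0$, then $a\cdot H\le-1$ on $|y|=K'$, so $\lambda\in\Nc_-$ by \eqref{eq:ann}. If $a_1=-a_0$, then $a\cdot H\ge C_0+1$ at the point $(K',0,0,0)$, so $\lambda\in\Nc_+$ by \eqref{eq:ann} and Lemma \ref{le:out}$(ii)$.

\smallskip
\noindent\emph{Step 2: A parameter in neither set.} Suppose that $\Nc=\Nc_+\cup\Nc_-$. Then $\Nc_+$ and $\Nc_-$ are compact. By Step 1, the nonempty compact sets
$$\Dc_\pm=\Nc_\pm\cup\{\lambda\in\Dc:\ a_1=\mp a_0\}$$
are disjoint. The function $h=\operatorname{dist}(\cdot,\Dc_+)-\operatorname{dist}(\cdot,\Dc_-)$ is negative on $\Dc_+$ and positive on $\Dc_-$. In particular it has no zero in $\Nc$.

By \eqref{eq:signs} and Proposition \ref{pr:red}, the five continuous functions $e_1,c_1,c_2,h,e_2$ have opposite signs on the two faces of $\Dc$ associated with $p,\sigma_1,\sigma_2,a_1,a_2$ respectively. The Poincar\'e--Miranda theorem \cite{Mi} states that such functions have a common zero. This is a zero of $h$ in $\Nc$, a contradiction.

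Hence there is $\lambda\in\Nc\setminus(\Nc_+\cup\Nc_-)$. For this $\lambda$, \eqref{eq:max} holds and $0<w\le1$ in $\Omega$. In $\overline{B_K}\setminus(T_1\cup T_2)$ we have $w=\kappa+O(\ep)$. Therefore $F(y,w)=f(w)$ everywhere.
\end{proof}

\subsection{Monotonicity of the profile.}

From now on $w$ is given by Proposition \ref{pr:top}.

\begin{lemma}[Two monotonicity properties]\label{le:mono}
For $k$ large:

\noindent$(i)$ $\partial_{y_4}w<0$ in $\Omega\cap\{y_4>0\}$.

\noindent$(ii)$ $\partial_{\theta_1}w<0$ in the wedge $\mathcal W=\{r_1>0,\ 0<\theta_1<\pi/k\}$.
\end{lemma}

\begin{proof}
$(i)$ The function $z=\partial_{y_4}w$ solves $\Ac z+(f'(w)-\beta-\frac12)z=0$, and it vanishes on $\{y_4=0\}$ by symmetry. Together with the $C^2$ expansion \eqref{eq:ann}, this gives
$$z=-\ep y_4\big(\tfrac12a_2+o(1)\big)\qquad\text{on }\partial\Omega .$$
Since $a_2\ge a_->0$, Lemma \ref{le:mp} and the strong maximum principle prove $(i)$.

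$(ii)$ The function $z=\partial_{\theta_1}w$ solves $\Ac z+(f'(w)-\beta)z=0$, and it vanishes on $\partial\mathcal W$ by symmetry. In the tubes $|w|\le C(1+v)$, so by \eqref{eq:v}
$$f'(w)\le C_1+C_1k^2(k\ell)^{1-p}\qquad\text{in }\R^4.$$
Fix $A\ge1$ with $C_1A^{-3}\le\frac1{16}$, and let $T^A=T_1\cap\{|\xi|\le A\}$. In $T_1\setminus T^A$ we have $k\ell\ge A$ and $r_1\le2$. In $T_2$ we have $k^2(k\ell)^{1-p}\le\ell^{-2}\le r_1^{-2}$. Outside the tubes, $f'(w)\le5$. Thus, for $k$ large,
\begin{equation}\label{eq:pot}
f'(w)\le C_2+\frac{k^2}{4r_1^2}\qquad\text{outside }T^A .
\end{equation}

In the inner coordinates of $T_1$, $\delta_1^\alpha w-U$ tends to $0$ locally uniformly. By \eqref{eq:w}, \eqref{eq:Ain} and Schauder estimates, it tends to $0$ in $C^2_{loc}$. Its $\tau$-derivative vanishes at $\tau=0$ and $\tau=\pi$, so this derivative is $o(\sin\tau)$ for $|\xi|\le A$. Proposition \ref{pr:U}$(iii)$ then gives $z<0$ in $\mathcal W\cap T^A$.

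We now test the equation of $z$ with $z_+\rho$ on $\mathcal W$. By \eqref{eq:pot},
$$\int_{\mathcal W}|\nabla z_+|^2\rho\le\int_{\mathcal W}\Big(C_2+\frac{k^2}{4r_1^2}\Big)z_+^2\rho .$$
On the other hand, the average of \eqref{eq:hardy} and of Poincar\'e's inequality in $\theta_1\in(0,\pi/k)$ reads
$$\int_{\mathcal W}|\nabla z_+|^2\rho\ge\int_{\mathcal W}\Big(\frac{k^2}{2r_1^2}+\frac{|y|^2}{32}-\frac12\Big)z_+^2\rho .$$
Since $\frac{k^2}{4r_1^2}+\frac{|y|^2}{32}\ge\frac k6>C_2+\frac12$, we get $z_+=0$ in $\mathcal W$. The strong maximum principle gives $z<0$.
\end{proof}

\subsection{End of the proof of Theorem \ref{th:main}.}

We now fix $k$, and constants may depend on $w$. Formula \eqref{eq:ss} defines a solution $u$ of the heat equation in \eqref{eq:u} for all $t<T$. Parabolic regularity on the time interval $[T-2,T-1]$ shows that $\nabla w$ and $\nabla^2w$ are bounded. For $x\in\R^4$ let
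$$w_x(y,s)=e^{-\beta s}u\big(x+e^{-s/2}y,\,T-e^{-s}\big)=w\big(y+e^{s/2}x\big).$$
The next lemma is proved in Appendix \ref{app:alt}.

\begin{lemma}[Behavior away from the origin]\label{le:alt}
Let $x_0\ne0$. As $s\to\infty$, $w_{x_0}(\cdot,s)$ converges locally uniformly to $\kappa$ if $x_0$ is a blowup point, and to $0$ otherwise.
\end{lemma}

Let $\mathcal S$ be the blowup set of $u$. It is closed and $\Gamma$-invariant, and it is a cone because $u$ is self-similar. By \eqref{eq:max}, $\max_{|x|=1}u(x,t)\to\infty$ as $t\to T$. By compactness, $\mathcal S$ meets the unit sphere.

\smallskip
\noindent\emph{Step 1: There is no blowup point in $\{x_4>0\}\cup\mathcal W$.} Suppose that $x_0$ is one. Let $D=\partial_{x_4}$ if $x_0\in\{x_4>0\}$, and $D=\partial_{\theta_1}$ otherwise. Put
$$q(y,s)=-(Du)\big(x_0+e^{-s/2}y,\,T-e^{-s}\big),\qquad\text{so that}\qquad\partial_sq=\Ac q+f'(w_{x_0})\,q .$$
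The first Dirichlet eigenvalue of $-\Ac$ in $B_L$ tends to $0$ as $L\to\infty$. Fix $L$ such that it is less than $\frac18$, and let $\varphi>0$ be the eigenfunction.

By Lemmas \ref{le:mono} and \ref{le:alt}, there is $s_1$ such that $q>0$ and $f'(w_{x_0})\ge\beta+\frac78$ on $\overline{B_L}\times[s_1,\infty)$; recall that $f'(\kappa)=\beta+1$. By comparison, $q\ge c\,e^{(\beta+3/4)s}\varphi$ there, for some $c>0$. But $q(0,s)\le Ce^{(\beta+1/2)s}$, since $\nabla w$ is bounded. This is a contradiction.

\smallskip
\noindent\emph{Step 2: Identification of $\mathcal S$.} Every point with $x''\neq0$ is mapped into $\{x_4>0\}$ by an element of $\Gamma$. By Step 1, $\mathcal S$ is therefore contained in the union of the half-lines $\{x''=0,\ \theta_1\in\frac\pi k\mathbb Z\}$.

Let $x_0=(e^{i\pi/k},0)$ and $\bar x=(e^{i\pi/(2k)},0)\in\mathcal W$. Lemma \ref{le:mono}$(ii)$ gives $u(x_0,t)\le u(\bar x,t)\le C$. So $w_{x_0}(0,s)$ does not tend to $\kappa$, and $x_0\notin\mathcal S$ by Lemma \ref{le:alt}. Hence $\mathcal S\subset\Sigma_k$. Since $\mathcal S$ is a closed $\Gamma$-invariant cone which meets the unit sphere, $\mathcal S=\Sigma_k$.

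\smallskip
Lemma \ref{le:alt} now gives part $(ii)$ of the theorem. Together with $w(0)>0$, it also completes part $(i)$. Outside $\Sigma_k$ the solution is locally bounded up to time $T$, so it converges locally uniformly by parabolic regularity. The limit is homogeneous by \eqref{eq:ss}. It is positive because $u>0$ and $\partial_tu>0$ for $|x|\ge K\sqrt{T-t}$, by Lemma \ref{le:out}$(i)$. This proves Theorem \ref{th:main}, subject to the three results whose proofs were postponed. \hfill$\square$

\section{The finite dimensional reduction.}\label{sec:red}

This section proves Proposition \ref{pr:red}. We estimate the terms of the equation, invert its linear part, solve it, and compute the multipliers. All functions on $\R^4$ are $\Gamma$-invariant.

Write $w=\kappa+\phi$ and $\phi=\phi_0+\psi$, with $\phi_0=V+\ep\,a\cdot H$. The left-hand side of \eqref{eq:proj} is $\Lc\phi+Q(y,\phi)$, where
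$$Q(y,\phi)=F(y,\kappa+\phi)-\kappa^p-p\kappa^{p-1}\phi .$$
Hence \eqref{eq:proj} is equivalent to
\begin{equation}\label{eq:psi}
\Lc\psi+P\psi+E+\Rc(\psi)=\sum_{j}(c_jZ_j+e_jH_j),
\end{equation}
with the potential, the error and the remainder
$$P=f'(V),\qquad E=\Lc V+Q(y,\phi_0),\qquad\Rc(\psi)=Q(y,\phi_0+\psi)-Q(y,\phi_0)-P\psi .$$

\subsection{Estimates on the terms of the equation.}

\begin{lemma}[Comparison of the weights]\label{le:wt}
We have
\begin{equation}\label{eq:w1}
v^p\le(k\ell)^{4-p}\omega_*\le\omega_*,\qquad\ep^2\ell^{-2}+v^2+v^{p-1}=o(\omega_*),\qquad\int\omega_*\jap y^2\rho\le C\ep .
\end{equation}
In $B_3$ we have $\omega^p\le C\omega_*$ and $\omega^2+\omega^{p-1}=o(\omega_*)$. Moreover,
\begin{equation}\label{eq:w2}
\int_{B_3}v^2\le C\ep^4,\qquad\int_{B_3}\omega^p\le C\ep^2,\qquad\int_{B_3}(\omega^3+\omega^{p-1})=o(\ep^2).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:v}, $v^p=\ep^2k^3(k\ell)^{-p}$, while the first term of $\omega_*$ is $\ep^2k^3(k\ell)^{-4}$. Since $k\ell\ge1$, the first claim follows.

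If $\ell\le k^{-2/3}$, then $\ep^2\ell^{-2}\le k\ell^2\omega_*\le k^{-1/3}\omega_*$. Otherwise $\ep^2\ell^{-2}\le\ep\ell^{-1/4}\omega_*\le k^{-1/21}\omega_*$. Next, $v^2\le\ep^2\ell^{-2}$, and $v^{p-1}$ is a weighted geometric mean of $v^2$ and $v^p$. The pointwise bounds in $B_3$ follow from $\omega\le C(v+\ep)$ and $\omega_*\ge\ep$.

For the integrals we use $\int_{T_j}g(d_j)\,dy\le C\int_0^{1/2}g(t)\,t^2dt$ for $g\ge0$, and $\ell\ge\frac12$ outside the tubes. This gives the last bound in \eqref{eq:w1}, as well as $\int_{B_3}v^2\le C\ep^4$ and $\int_{B_3}v^p\le C\ep^2$. H\"older's inequality then gives $\int_{B_3}(v^3+v^{p-1})=o(\ep^2)$.
\end{proof}

\begin{lemma}[The potential, the error and the remainder]\label{le:terms}
The following hold.

\noindent$(i)$ $P\omega\le\big(C(k\ell)^{4-p}+o(1)\big)\,\omega_*$.

\noindent$(ii)$ $\|E\|_*=o(1)$.

\noindent$(iii)$ If $\|\psi_1\|,\|\psi_2\|\le t\le1$, then $\|\Rc(\psi_1)-\Rc(\psi_2)\|_*\le(Ct+o(1))\,\|\psi_1-\psi_2\|$.
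\end{lemma}

\begin{proof}
The function $P$ is supported in $B_2$, where $P\omega\le C(v^p+v^{p-1})$. So $(i)$ follows from Lemma \ref{le:wt}.

Considering $|\phi|\le1$ and $|\phi|\ge1$ separately, we find
\begin{align*}
|Q-f(\phi)|&\le C(\phi^2+|\phi|^{p-1}),&|\partial_\phi Q-f'(\phi)|&\le C(|\phi|+|\phi|^{p-2})&&\text{for }|y|\le3,\\
|Q|&\le C\phi^2,&|\partial_\phi Q|&\le C\min(|\phi|,1)&&\text{for }|y|>3.
\end{align*}

For $(ii)$, we use \eqref{eq:Ain}, the equation of $U$, Proposition \ref{pr:U}$(i)$ and $|R_j^2/r_j^2-1|\le C\ell$. They give $|\Lc V+f(V)|\le C\ep^2\ell^{-2}$ in the tubes, the terms due to the cutoff being $O(\ep^2)$. In $B_3$ we have $|\phi_0|\le C\omega$ and $|\phi_0-V|\le C\ep$, so $|Q(y,\phi_0)-f(V)|\le C(\omega^2+\omega^{p-1})$. Outside $B_3$ we have $|E|\le C\ep^2\jap y^4$. Each of these bounds is $o(\omega_*)$.

For $(iii)$, let $\phi=\phi_0+\psi$ with $\|\psi\|\le t$. In $B_3$ we have $|\phi|\le C\omega$ and $|\phi-V|\le t\omega+C\ep$. Therefore
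$$|\partial_\phi Q(y,\phi)-P|\,\omega\le C(\omega^2+\omega^{p-1})+Ct\,\omega^p\le(Ct+o(1))\,\omega_* .$$
Outside $B_3$ we have $P=0$ and $\omega\le2\ep\gamma$, so
$$|\partial_\phi Q(y,\phi)|\,\omega\le C\min(\ep\gamma,1)\jap y^{-2}\omega_*\le\frac C{|\log\ep|}\,\omega_* .$$
The mean value theorem gives $(iii)$.
\end{proof}

\subsection{The linear problem.}

Let $\Pi$ be the orthogonal projection of $L^2_\rho$ onto the span of $H_1,H_2$. For a $\Gamma$-invariant $g\in L^2_\rho$, let $\Gc g$ be the unique $\Gamma$-invariant solution $\psi\in H^1_\rho$ of
$$-\Lc\psi=g-\Pi g,\qquad\Pi\psi=0.$$

\begin{lemma}[Inversion of $\Lc$]\label{le:G}
For $k$ large, $\|\Gc g\|\le C\|g\|_*$.
\end{lemma}

\begin{proof}
\emph{Step 1: A barrier.} We construct $b$ with $|b|\le C\omega$ and $(1-\Ac)b\ge\omega_*$. Let $\Psi(|\xi|)$ be the Newtonian potential of $\jap\xi^{-4}$ in $\R^3$. It satisfies $0<\Psi(t)\le C\jap t^{-1}$ and $|\Psi'(t)|\le C\jap t^{-2}$. In the tubes, set
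$$b_1=\ep^2k\,\Psi(kd)-4\ep\,\ell^{1/4}.$$
This is a function of $d$, so \eqref{eq:Ain} gives $\Ac b_1=b_1''+\frac2db_1'+O(|b_1'|)$. A direct computation shows that
$$-b_1''-\tfrac2db_1'\ge\ep^2k^{-1}\ell^{-4}+\tfrac54\ep\,\ell^{-7/4},\qquad|b_1|+|b_1'|\le C\big(\ep^2\ell^{-2}+\ep\,\ell^{-3/4}\big).$$
Let $b_0=(\chi_1+\chi_2)b_1$. We have $C\ell^{-3/4}\le\frac14\ell^{-7/4}+C'$, and the terms due to the cutoff are $O(\ep)$. With \eqref{eq:w1} we obtain
$$(1-\Ac)b_0\ge\ep^2k^{-1}\ell^{-4}+\ep\,\ell^{-7/4}-C\ep-o(\omega_*)\qquad\text{in }\R^4 .$$
Finally,
\begin{equation}\label{eq:gam}
\Ac\gamma=\Big(\frac12-\frac{3|y|^2}{64}\Big)\gamma .
\end{equation}
Hence $b=2b_0+C''\ep\gamma$ has the required properties if $C''$ is large.

\smallskip
\noindent\emph{Step 2: Conclusion.} Let $|g|\le\omega_*$ and $h=(1-\Ac)^{-1}g$. The resolvent preserves positivity, so $|h|\le b\le C\omega$. Since the circles have codimension $3$, this implies
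$$\|h\|_{L^2_\rho}+\|h\|_{L^{5/2}(B_{11})}\le C\ep .$$
Since $\Pi g=2\Pi h$, the function $\zeta=\Gc g-h$ satisfies
$$-\Lc\zeta=2(h-\Pi h),\qquad\Pi\zeta=-\Pi h.$$
Therefore $\|\zeta\|_{L^2_\rho}\le C\ep$. Interior estimates and the embedding $W^{2,5/2}\subset L^\infty$ in dimension $4$ give $|\zeta|\le C\ep$ in $B_{10}$. For $|y|\ge10$ we have $|\Lc\zeta|\le C\ep\gamma$, and $-\Lc\gamma\ge\gamma$ by \eqref{eq:gam}. Lemma \ref{le:mp}, applied to $\pm\zeta-C'\ep\gamma$, gives $|\zeta|\le C'\ep\gamma$ there.
\end{proof}

We now include the potential. For a function $\psi$, let $\hat\psi_j$ denote $\delta_j^\alpha\psi$ written in the inner coordinates of $T_j$.

\begin{lemma}[Inversion of $\Lc+P$]\label{le:lin}
For $k$ large and $\|g\|_*<\infty$, there is a unique pair $(\psi,c)$, with $\psi$ continuous, $\|\psi\|<\infty$ and $c\in\R^2$, such that
\begin{equation}\label{eq:lin}
\psi=\Gc\Big(P\psi+g-\sum_jc_jZ_j\Big),\qquad\int_\Cc\hat\psi_jZ=0\quad(j=1,2).
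\end{equation}
It satisfies $\|\psi\|+|c|\le C\|g\|_*$. Moreover,
\begin{equation}\label{eq:lin2}
\Lc\psi+P\psi+g=\sum_j(c_jZ_j+e_jH_j)\qquad\text{with}\quad|e|\le C\ep\big(\|\psi\|+|c|+\|g\|_*\big).
\end{equation}
\end{lemma}

\begin{proof}
Any solution of \eqref{eq:lin} satisfies \eqref{eq:lin2}, by the definition of $\Gc$, Lemma \ref{le:terms}$(i)$ and the last bound in \eqref{eq:w1}. Since $P$ is supported in $B_2$, \eqref{eq:lin} is an equation for the restriction of $\psi$ to $\overline{B_2}$ and for $c$. On $C(\overline{B_2})\times\R^2$ it is a compact perturbation of the identity. By the Fredholm alternative, it is enough to prove the a priori estimate.

If the estimate fails, there is a sequence $k\to\infty$ along which $\lambda$ converges, $\|\psi\|+|c|=1$ and $\|g\|_*\to0$. On $T_j$ we have
$$|\hat\psi_j|\le C\jap\xi^{-1}+o(1),\qquad\delta_j^{\alpha+2}\omega_*\le C.$$
Multiply \eqref{eq:lin2} by $\delta_j^{\alpha+2}$ and use \eqref{eq:Ain}. By elliptic estimates, along a subsequence, $c_j\to\bar c_j$ and $\hat\psi_j\to z\in X_1$ in $C^1_{loc}(\Cc)$, where
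$$\Delta z+pU^{p-1}z=\bar c_jZ,\qquad\int_\Cc zZ=0 .$$
Multiplying by $\partial_{\xi_1}U$ and integrating by parts gives $\bar c_j=0$. Since $k_{3-j}\to\infty$, the limit $z$ is invariant under all rotations in $(\xi_2,\xi_3)$. By Proposition \ref{pr:U}$(ii)$ it is a multiple of $\partial_{\xi_1}U$, and the orthogonality condition gives $z=0$.

Thus $c\to0$, and $\psi/\omega\to0$ uniformly on $\{k\ell\le A\}$ for every $A$. Lemma \ref{le:terms}$(i)$ gives $\limsup\|P\psi\|_*\le CA^{-1/2}$ for every $A\ge1$, so $\|P\psi\|_*\to0$. By Lemma \ref{le:G}, $\|\psi\|\to0$. This is a contradiction.
\end{proof}

\subsection{Proof of parts $(i)$ and $(ii)$ of Proposition \ref{pr:red}.}

Let $\mathcal T$ be the map $g\mapsto\psi$ of Lemma \ref{le:lin}. By Lemma \ref{le:terms}, there is a fixed $t_0>0$ such that, for $k$ large, the map
$$\psi\mapsto\mathcal T\big(E+\Rc(\psi)\big)$$
is a contraction of the ball $\{\|\psi\|\le t_0\}$. Its fixed point solves \eqref{eq:psi}, with
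\begin{equation}\label{eq:small}
\|\psi\|+|c|+\ep^{-1}|e|\le C\|E\|_*=o(1).
\end{equation}
Near $|y|=3$ we have $0<w<1$, so the two definitions of $F$ agree there. Elliptic regularity gives $w\in C^4$. This proves $(i)$.

For $(ii)$, fix $k$ and let $\lambda_n\to\lambda$. The corresponding multipliers are bounded. The functions $\psi_n$ are bounded in $C^1_{loc}$ and are dominated by $C\gamma$. Along a subsequence, all of them converge. The operator $\Gc$ is bounded on $L^2_\rho$ and does not depend on $\lambda$, so we can pass to the limit in \eqref{eq:lin} by dominated convergence. The limit is a fixed point for the parameter $\lambda$, in the ball of radius $t_0$. Such a fixed point is unique, which proves $(ii)$.

\subsection{Proof of parts $(iii)$ and $(iv)$ of Proposition \ref{pr:red}.}

\paragraph{$\bullet$ Projection on the neutral modes.}
We multiply \eqref{eq:proj} by $H_i\rho$ and integrate. Since $\Lc H_i=0$, $\int|Z_j|\le C\ep^2$ and $c=o(1)$, we get
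$$e_i=\int Q(y,\phi)H_i\rho+o(\ep^2).$$
Since $f''(\kappa)=p/\kappa$, we have
$$Q=\frac p{2\kappa}\phi^2+f(\phi)+O\big(|\phi|^3+|\phi|^{p-1}\big)\ \text{ in }B_3,\qquad Q=\frac p{2\kappa}\phi^2+O\big(|\phi|^3\big)\ \text{ outside }B_3 .$$
The error terms contribute $o(\ep^2)$, by \eqref{eq:w2} and because $\gamma^3\jap y^2\rho$ is integrable.

For the quadratic term, we write $\phi=\ep\,a\cdot H+O(v)+o(\ep\gamma)$. Then \eqref{eq:cubic} and \eqref{eq:w2} give
$$\frac p{2\kappa}\int\phi^2H_i\rho=-\frac p\kappa a_i^2\ep^2+o(\ep^2).$$
For the remaining term, $\int_{B_3}|f(\phi)-f(V)|\le\int_{B_3}\big(o(\omega^p)+C\ep\,\omega^{p-1}\big)=o(\ep^2)$. We have $f(V)=V_1^p-V_2^p$. By \eqref{eq:vol}, the identity $3-\alpha p=1-\alpha$ and dominated convergence,
$$\int V_j^pH_i\rho=\delta_j^{1-\alpha}\Big(R_j\rho(R_j)\,H_i|_{S_j}\int_\Cc U^p+o(1)\Big)=\ep^2\Big(\frac k{k_j}\Big)^{1-\alpha}\mu(R_j)\,H_i|_{S_j}+o(\ep^2).$$
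Here $H_i|_{S_j}$ equals $1-R_j^2/4$ if $i=j$, and $1$ otherwise. Since $(k/k_2)^{1-\alpha}=\nu+o(1)$, comparison with \eqref{eq:M} proves $(iii)$.

\paragraph{$\bullet$ Projection on the radial modes.}
We use a local Pohozaev identity. In $B_3$ we have $|\phi|\le C\omega$. We also have $|\Lc\phi|\le C\omega_*$ there, by \eqref{eq:proj}, \eqref{eq:small} and Lemma \ref{le:wt}. Interior estimates on balls of radius $\ell/2$ give
\begin{equation}\label{eq:grad}
|\nabla w|\le C\big(\ep^2\ell^{-2}+\ep\,\ell^{-1}\big),\qquad|w|\le C(1+v)\qquad\text{in }T_j .
\end{equation}
Elliptic estimates in the inner coordinates also give $\delta_j^\alpha w-(-1)^{j+1}U\to0$ in $C^1_{loc}(\Cc)$.

The quantity $\delta_j^{1-2\alpha}$ is comparable to $\ep^4k=k^{2\alpha-1}$, and it tends to infinity because $p\le p_+<5$. By \eqref{eq:grad}, for $A\ge1$,
$$\int_{T_j\cap\{|\xi|\ge A\}}\big(|\nabla w|^2+|w|^{p+1}\big)\le CA^{-1}\delta_j^{1-2\alpha}+C .$$
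Recall that $\int_\Cc|\nabla U|^2=\int_\Cc U^{p+1}$. It follows that each of the two measures $\delta_j^{2\alpha-1}|\nabla w|^2dy$ and $\delta_j^{2\alpha-1}|w|^{p+1}dy$ on $T_j$ concentrates on $S_j$, with mass $R_j\int_\Cc U^{p+1}+o(1)$.

Let $Y=\chi_j\,y$. Integration by parts gives
$$\int\big(\Ac w+f(w)\big)(Y\cdot\nabla w)\rho=-\int DY(\nabla w,\nabla w)\,\rho+\int\Big(\frac{|\nabla w|^2}2-\frac{|w|^{p+1}}{p+1}\Big)\operatorname{div}(\rho Y).$$
Near $S_j$ we have $DY=\mathrm{Id}$ and $\operatorname{div}(\rho Y)=(4-\frac12|y|^2)\rho$. Moreover,
$$-1+\Big(\frac12-\frac1{p+1}\Big)\Big(4-\frac{R_j^2}2\Big)=\frac{R_*^2-R_j^2}{4(1+\alpha)} .$$
So the right-hand side of the identity equals
\begin{equation}\label{eq:poh1}
\delta_j^{1-2\alpha}\Big(\frac{R_*^2-R_j^2}{4(1+\alpha)}\,R_j\rho(R_j)\int_\Cc U^{p+1}+o(1)\Big).
\end{equation}

On the other hand, $\Ac w+f(w)=\beta w+e\cdot H+c_jZ_j$ in $T_j$. After one integration by parts, the first two terms contribute $O(1)$ to the left-hand side, because $\int_{T_j}w^2\le C$. By \eqref{eq:vol}, the left-hand side therefore equals
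\begin{equation}\label{eq:poh2}
(-1)^{j+1}c_j\,\delta_j^{-2\alpha}\Big(R_j^2\rho(R_j)\int_\Cc Z\,\partial_{\xi_1}U+o(1)\Big)+O(1).
\end{equation}
Let $|\sigma_j|=\sigma_0$ and let $k$ be large. Since $\delta_j^{1-2\alpha}\to\infty$, comparing \eqref{eq:poh1} with \eqref{eq:poh2} shows that $(-1)^{j+1}c_j$ has the sign of $R_*-R_j=-\sigma_j$. This is $(iv)$, and Proposition \ref{pr:red} is proved. \hfill$\square$

\appendix
\section{Two auxiliary results.}

\subsection{Proof of Proposition \ref{pr:U}.}\label{app:U}

We bifurcate from the three dimensional Aubin--Talenti bubble. The idea is that of Dancer \cite{Da}, who obtained periodic solutions of $\Delta U-U+U^p=0$ from the ground state in one dimension less; see Luo \cite{Lu} for a variational construction of such solutions. Our equation has no linear term, and the dilations of the bubble add one dimension to the kernel.

Let $W=3^{1/4}b^{1/2}(1+b^2|\xi|^2)^{-1/2}$, so that $\Delta W+W^5=0$ in $\R^3$. Put
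$$W_s=e^{s/2}W(e^s\,\cdot),\qquad\dot W=\partial_sW_s|_{s=0}.$$
We use the following classical fact \cite{BE}. The first two eigenvalues of $-\Delta z=\Lambda W^4z$ in $\dot H^1(\R^3)$ are $1$, which is simple, and $5$, whose eigenspace is spanned by $\dot W$ and the $\partial_{\xi_i}W$. Consequently $\Delta+5W^4$ has exactly one positive eigenvalue on $L^2(\R^3)$. It is simple, with a positive, radial, exponentially decaying eigenfunction $\Phi$. We choose $b$ so that this eigenvalue is $1$.

\smallskip
\noindent\emph{Step 1: The functional setting.} For $g\in X_4$ there is a unique $Gg\in X_1$ with $-\Delta Gg=g$, and
\begin{equation}\label{eq:G}
\jap\xi|Gg|+\jap\xi^2|\nabla Gg|\le C\|g\|_{X_4}.
\end{equation}
Existence, uniqueness and the first bound follow from the maximum principle, with the Newtonian potential of $\jap\xi^{-4}$ in $\R^3$ as a barrier. The second bound follows from interior estimates for the periodic extension on balls of radius $\jap\xi/2$. Integration by parts shows that $G$ is symmetric.

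The map $\Fc(U,p)=U-G(|U|^{p-1}U)$ is of class $C^4$ from $X_1\times(\frac92,6)$ to $X_1$. The operator $z\mapsto G(5W^4z)$ is compact on $X_1$. Indeed, $W^4$ can be replaced by a compactly supported function at the cost of a small error in norm. Compactness then follows from \eqref{eq:G} on the support, and from the maximum principle outside it. Thus $D_U\Fc(W,5)$ is Fredholm of index $0$.

Expanding in Fourier series in $\tau$, we see that its kernel is spanned by the $\partial_{\xi_i}W$ and by
$$z_1=\dot W,\qquad z_2=\Phi\cos\tau .$$
The operator is symmetric for the product $(g,h)=\int_\Cc5W^4gh$, so its range is the orthogonal complement of its kernel.

\smallskip
\noindent\emph{Step 2: The branch.} We restrict to functions which are radial in $\xi$, and write $U=W_s+tz_2+\zeta$ with $(\zeta,z_1)=(\zeta,z_2)=0$. Near $(s,t,p)=(0,0,5)$, the implicit function theorem gives a $C^4$ function $\zeta(s,t,p)$ for which $\Fc(U,p)$ lies in the span of $z_1,z_2$. It satisfies $\zeta(s,0,5)=0$ and $\partial_t\zeta(0,0,5)=0$. It remains to solve
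$$g_i(s,t,p):=(\Fc(U,p),z_i)=\int_\Cc\big(5W^4U-|U|^{p-1}U\big)z_i=0,\qquad i=1,2.$$
The symmetry $\tau\mapsto\tau+\pi$ shows that $g_1$ is even in $t$, and that $g_2=th$ with $h$ even in $t$ and of class $C^3$. At $(0,0,5)$ we have $g_1=h=\partial_sg_1=0$, and
$$\partial_pg_1=-\int_\Cc W^5\dot W\log W=-\frac1{12}\int_\Cc W^6,\qquad\partial_sh=-20\int_\Cc W^3\dot Wz_2^2=-2\int_\Cc z_2^2 .$$
The first value is obtained by differentiating $\int W_s^6$ and $\int W_s^6\log W_s$ at $s=0$. The second is obtained by differentiating the eigenvalue $e^{2s}$ of $\Delta+5W_s^4$.

Hence $D_{(s,p)}(g_1,h)$ is invertible. The equations $g_1=h=0$ define even $C^3$ functions $s(t)$ and $p(t)$, and solutions
$$U=W+tz_2+O(t^2)\qquad\text{in }X_1 .$$
These solutions are positive for small $t$, since $W\ge c\jap\xi^{-1}$, and therefore they are smooth. Interior estimates on balls of radius $\jap\xi/2$ give part $(i)$. Since $U=G(U^p)$, \eqref{eq:G} also gives
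\begin{equation}\label{eq:Ut}
\partial_\tau U=-t\,\Phi\sin\tau+O\big(t^2\jap\xi^{-2}\big).
\end{equation}
Multiplying the equation by $\xi\cdot\nabla_\xi U+\frac12U$ and integrating, we find
$$\int_\Cc(\partial_\tau U)^2=\frac{5-p}{2(p+1)}\int_\Cc U^{p+1}.$$
With \eqref{eq:Ut}, this yields $p''(0)<0$. So $p'(t)<0$ for small $t>0$, and this part of the branch can be parametrized by $p\in(p_*,5)$.

\smallskip
\noindent\emph{Step 3: Nondegeneracy.} Let $t>0$ be small. The radial part of $\ker D_U\Fc(U,p)$ is isomorphic to the kernel of $D_{(s,t)}(g_1,g_2)$. On the branch we have $Dg_2=t\,Dh$. The kernel of $D_{(s,t,p)}(g_1,h)$ is spanned by $(s'(t),1,p'(t))$, whose last component is not zero. So the radial part of the kernel is trivial.

The functions with zero spherical means in $\xi$ form a complementary invariant subspace. On it, the kernel has dimension $3$ at $t=0$, hence dimension at most $3$ for small $t$. It contains the $\partial_{\xi_i}U$. This proves $(ii)$.

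\smallskip
\noindent\emph{Step 4: Monotonicity.} The function $z=t^{-1}\partial_\tau U\in H^1(\Cc)$ solves $\Delta z+pU^{p-1}z=0$ and vanishes at $\tau=0$ and $\tau=\pi$. By \eqref{eq:Ut} and elliptic estimates, it tends to $-\Phi\sin\tau$ in $C^1_{loc}$ as $t\to0$.

Fix $A_0$ such that $pU^{p-1}\le\frac12$ for $|\xi|\ge A_0$ and all small $t$. For $t$ small, $z<0$ on $\{|\xi|\le A_0,\ 0<\tau<\pi\}$. Testing with $z_+$ on the slab $\{0<\tau<\pi\}$ and using Poincar\'e's inequality, we get
$$\int z_+^2\le\int|\nabla z_+|^2\le\frac12\int z_+^2 .$$
So $z\le0$ in the slab. The strong maximum principle and Hopf's lemma give $(iii)$. The constants are locally uniform in $p$, because $U$ depends continuously on $p$ in $C^2_{loc}$. \hfill$\square$

\subsection{Proof of Lemma \ref{le:alt}.}\label{app:alt}

We use the Liouville theorem of Giga and Kohn \cite[Theorem 1]{GK85}: \emph{if $p>1$ and $(n-2)p\le n+2$, the only bounded solutions of \eqref{eq:w} in $\R^n$ are $0$ and $\pm\kappa$.}

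Each function $w_x$ is bounded together with its first two space derivatives, and it solves
\begin{equation}\label{eq:ws}
\partial_sw_x=\Ac w_x-\beta w_x+f(w_x).
\end{equation}

\noindent\emph{Step 1: The limit is $0$ or $\kappa$.} The energy
$$\int\Big(\frac12|\nabla w_{x_0}|^2+\frac\beta2w_{x_0}^2-\frac{|w_{x_0}|^{p+1}}{p+1}\Big)\rho$$
is bounded, and its derivative in $s$ is $-\int(\partial_sw_{x_0})^2\rho$. Hence every locally uniform limit $\bar w$ of $w_{x_0}(\cdot,s_n)$, with $s_n\to\infty$, is a bounded solution of \eqref{eq:w}. It is nonnegative, because $w>0$ in $\Omega$ and $x_0\ne0$.

By the definition of $w_{x_0}$ we have $x_0\cdot\nabla w_{x_0}=2e^{-s/2}\partial_sw_{x_0}$. By \eqref{eq:ws}, this tends to $0$ locally uniformly. So $\bar w$ is constant in the direction of $x_0$, and it solves \eqref{eq:w} in $\R^3$. Since $p<5$, $\bar w$ is $0$ or $\kappa$. As $s\mapsto w_{x_0}(0,s)$ is continuous, the limit does not depend on the sequence. If it is $\kappa$, then $x_0$ is clearly a blowup point.

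\smallskip
\noindent\emph{Step 2: If the limit is $0$, then $x_0$ is not a blowup point.} This fact is due to Giga and Kohn \cite{GK89}. We include a short proof along the lines of \cite{AHV}. Let $n_x(s)=\|w_x(s)\|_{L^2_\rho}$. By comparison,
\begin{equation}\label{eq:cmp}
|w_x(s+\varsigma)|\le e^{C\varsigma}e^{\varsigma\Ac}|w_x(s)|\qquad\text{for }\varsigma\ge0 .
\end{equation}
By hypercontractivity \cite{Ne}, there is $\varsigma_0>0$ such that $e^{\varsigma_0\Ac}$ is bounded from $L^2_\rho$ to $L^{2p}_\rho$. Hence $\|f(w_x(s))\|_{L^2_\rho}\le Cn_x(s-\varsigma_0)^p$.

Given $s_0$, set $m(s)=\sup_{s_0\le s'\le s}e^{\beta(s'-s_0)}n_x(s')$. We use \eqref{eq:cmp} on $[s_0,s_0+\varsigma_0]$, and Duhamel's formula for \eqref{eq:ws} afterwards. Since $p\beta-\beta=1$, we obtain
$$m(s)\le Cn_x(s_0)+Cm(s)^p,$$
with $C$ independent of $x$, $s_0$ and $s$. By continuity, if $n_x(s_0)$ is below a fixed threshold, then $m(s)\le2Cn_x(s_0)$ for all $s\ge s_0$.

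If $w_{x_0}\to0$, this smallness holds at $x=x_0$ for some $s_0$. It then holds, with the same $s_0$, for all $x$ near $x_0$. The kernel of $e^{\Ac}$ at $y=0$ is bounded by $C\rho$, so \eqref{eq:cmp} gives
$$|u(x,T-e^{-s})|=e^{\beta s}|w_x(0,s)|\le Ce^{\beta s}n_x(s-1)\le Ce^{\beta s_0}$$
for these $x$ and all $s\ge s_0+1$. Thus $u$ is bounded near $(x_0,T)$. \hfill$\square$

\begin{thebibliography}{99}\small

\bibitem{AHV} D. Andreucci, M. A. Herrero, J. J. L. Vel\'azquez, Liouville theorems and blow up behaviour in semilinear reaction diffusion systems, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 14 (1997), 1--53.

\bibitem{BE} G. Bianchi, H. Egnell, A note on the Sobolev inequality, \emph{J. Funct. Anal.} 100 (1991), 18--24.

\bibitem{BK} J. Bricmont, A. Kupiainen, Universality in blow-up for nonlinear heat equations, \emph{Nonlinearity} 7 (1994), 539--575.

\bibitem{BQ} C. Budd, Y.-W. Qi, The existence of bounded solutions of a semilinear elliptic equation, \emph{J. Differential Equations} 82 (1989), 207--218.

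\bibitem{CM} X.-Y. Chen, H. Matano, Convergence, asymptotic periodicity, and finite-point blow-up in one-dimensional semilinear heat equations, \emph{J. Differential Equations} 78 (1989), 160--190.

\bibitem{CRS} C. Collot, P. Rapha\"el, J. Szeftel, On the stability of type I blow up for the energy super critical heat equation, \emph{Mem. Amer. Math. Soc.} 260 (2019).

\bibitem{Da} E. N. Dancer, New solutions of equations on $\R^n$, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 30 (2001), 535--563.

\bibitem{dPMPP} M. del Pino, M. Musso, F. Pacard, A. Pistoia, Torus action on $S^n$ and sign-changing solutions for conformally invariant equations, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 12 (2013), 209--237.

\bibitem{dPMWZ} M. del Pino, M. Musso, J. Wei, Y. Zhou, Collapsing-tube type II blow-up for the energy-supercritical heat equation, arXiv:2607.16733.

\bibitem{FM} A. Friedman, B. McLeod, Blow-up of positive solutions of semilinear heat equations, \emph{Indiana Univ. Math. J.} 34 (1985), 425--447.

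\bibitem{GNZ} T.-E. Ghoul, V. T. Nguyen, H. Zaag, Blowup solutions for a reaction-diffusion system with exponential nonlinearities, \emph{J. Differential Equations} 264 (2018), 7523--7579.

\bibitem{GK85} Y. Giga, R. V. Kohn, Asymptotically self-similar blow-up of semilinear heat equations, \emph{Comm. Pure Appl. Math.} 38 (1985), 297--319.

\bibitem{GK89} Y. Giga, R. V. Kohn, Nondegeneracy of blowup for semilinear heat equations, \emph{Comm. Pure Appl. Math.} 42 (1989), 845--884.

\bibitem{Il} T. Ilmanen, Lectures on mean curvature flow and related equations, arXiv:2601.21952.

\bibitem{Le} L. A. Lepin, Self-similar solutions of a semilinear heat equation, \emph{Mat. Model.} 2 (1990), 63--74.

\bibitem{Lu} Y. Luo, On Dancer-type solutions for the Lane--Emden equation via semivirial-vanishing geometry, arXiv:2606.01692.

\bibitem{MaZ} N. Masmoudi, H. Zaag, Blow-up profile for the complex Ginzburg--Landau equation, \emph{J. Funct. Anal.} 255 (2008), 1613--1666.

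\bibitem{Me} F. Merle, Solution of a nonlinear heat equation with arbitrarily given blow-up points, \emph{Comm. Pure Appl. Math.} 45 (1992), 263--300.

\bibitem{MRS} F. Merle, P. Rapha\"el, J. Szeftel, On strongly anisotropic type I blowup, \emph{Int. Math. Res. Not.} (2020), 541--606.

\bibitem{MZ97} F. Merle, H. Zaag, Stability of the blow-up profile for equations of the type $u_t=\Delta u+|u|^{p-1}u$, \emph{Duke Math. J.} 86 (1997), 143--195.

\bibitem{MZ21} F. Merle, H. Zaag, Behavior rigidity near non-isolated blow-up points for the semilinear heat equation, arXiv:2103.12795.

\bibitem{MZ22} F. Merle, H. Zaag, On degenerate blow-up profiles for the subcritical semilinear heat equation, arXiv:2205.06795.

\bibitem{Mi} C. Miranda, Un'osservazione su un teorema di Brouwer, \emph{Boll. Un. Mat. Ital.} (2) 3 (1940), 5--7.

\bibitem{Ne} E. Nelson, The free Markoff field, \emph{J. Funct. Anal.} 12 (1973), 211--227.

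\bibitem{Tr} W. C. Troy, The existence of bounded solutions of a semilinear heat equation, \emph{SIAM J. Math. Anal.} 18 (1987), 332--336.

\bibitem{Ve} J. J. L. Vel\'azquez, Estimates on the $(n-1)$-dimensional Hausdorff measure of the blow-up set for a semilinear heat equation, \emph{Indiana Univ. Math. J.} 42 (1993), 445--476.

\bibitem{WWW} K. Wang, J. Wei, K. Wu, F-stability, entropy and energy gap for supercritical Fujita equation, arXiv:2407.20035.

\bibitem{WY} J. Wei, S. Yan, Infinitely many solutions for the prescribed scalar curvature problem on $\mathbb S^N$, \emph{J. Funct. Anal.} 258 (2010), 3048--3081.

\bibitem{We} F. B. Weissler, Single point blow-up for a semilinear initial value problem, \emph{J. Differential Equations} 55 (1984), 204--224.

\bibitem{Za02} H. Zaag, On the regularity of the blow-up set for semilinear heat equations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 19 (2002), 505--542.

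\bibitem{Za06} H. Zaag, Determination of the curvature of the blow-up set and refined singular behavior for a semilinear heat equation, \emph{Duke Math. J.} 133 (2006), 499--525.

\end{thebibliography}

\end{document}
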